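\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Maj}{\mathfrak{M}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Traces in Thin Subgroups of the Modular Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Local--global theorems of density one are known for the matrix entries
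  of large thin subgroups of $\SL_2(\Z)$. The analogous statement for
  traces, that is, for lengths of closed geodesics, was conjectured by
  Kontorovich and Zhang, who proved it for groups with a parabolic
  element. We prove it for every finitely generated subgroup whose
  critical exponent exceeds an absolute constant $\delta_0<1$. The bound
  for the exceptional set saves a power, so that almost all admissible
  prime numbers are traces as well.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the oldest questions in Number Theory asks whether an integer that
is represented modulo every $q$ is represented over $\Z$. The question
still makes sense if the variables are confined to a subgroup $\Lambda$
of $\SL_2(\Z)$ which is \emph{thin}, that is, Zariski dense and of
infinite index. The size of a finitely generated group $\Lambda$ is
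measured by its \emph{critical exponent} $\delta\le 1$. If
$\delta>\frac12$, then by Lax and Phillips \cite{LP}
\begin{equation}\label{eq:LP}
  \#\{\lambda\in\Lambda:\ \norm{\lambda}\le X\}\sim C_\Lambda X^{2\delta}
  \qquad (X\to\infty)
\end{equation}
with $C_\Lambda>0$. A linear form on $\Lambda$ should therefore take a
typical value $t$ about $t^{2\delta-1}$ times, unless congruences forbid
this value.

The affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS1,BGS2} gives
almost prime values in great generality. Much more is known for a single
matrix entry. Bourgain and Kontorovich showed that an entry takes almost
all locally allowed values when $\delta$ is close to $1$ \cite{BK1}, and
they obtained Zaremba's conjecture for a set of density one \cite{BK2}.
For individual denominators we refer to the recent preprints of Shkredov
\cite{Shk} and Zhang \cite{Zha}.

The \emph{trace} is of particular interest, because a matrix of trace
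$t>2$ defines a closed geodesic of length $2\operatorname{arcosh}(t/2)$
on the surface $\Lambda\backslash\mathbb{H}$. Let us call $t$
\emph{admissible} if for every $q\ge1$ there is $\lambda\in\Lambda$ with
$\tr\lambda\equiv t\bmod q$. The \emph{Asymptotic Length-Saturation
Conjecture} of Kontorovich and Zhang \cite{KZ} predicts that almost every
admissible integer is a trace as soon as $\delta>\frac12$. They proved
this when $\Lambda$ has a parabolic element, in which case the traces
contain whole arithmetic progressions, and they pointed out that without
this assumption even a positive proportion of traces was out of reach.
The closest results without parabolic elements concern continued fraction
semigroups with large alphabets. There Bourgain and Kontorovich found
traces $t$ with $t^2-4$ squarefree \cite{BK3}, as well as the exponent of
distribution $\frac13-\varepsilon$ and traces with at most four prime
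factors \cite{BK4}.

Our aim is to prove the conjecture for all subgroups of large critical
exponent, with no further assumption on their geometry.

\begin{theorem}\label{th:main}
  There is an absolute constant $\delta_0<1$ with the following property.
  If $\Lambda$ is a finitely generated subgroup of $\SL_2(\Z)$ with
  critical exponent $\delta>\delta_0$, then for some $c=c(\Lambda)>0$
  \[
    \#\{1\le t\le X:\ t\text{ admissible},\ t\notin\tr\Lambda\}
    \ll_\Lambda X^{1-c}.
  \]
\end{theorem}

The admissible integers form a finite union of residue classes
(Lemma~\ref{le:bad}). For prime numbers $p$ we get
\[
  \#\{p\le X:\ p\in\tr\Lambda\}
  =\#\{p\le X:\ p\text{ admissible}\}+O(X^{1-c}).
\]
Hence a positive proportion of the primes are traces, provided that for
every $q$ some trace is coprime to $q$. We have not computed $\delta_0$.
It is very close to $1$, and the conjecture remains open for
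$\frac12<\delta\le\delta_0$.

\subsection*{Method and plan of the paper}

We apply the circle method to the trace of a product of independent
random elements of $\Lambda$. Products of this kind go back to
\cite{BK1,BK2}, and the difficulty lies in the minor arcs.

On the minor arcs (Section~\ref{sec:minor}) we leave the group $\Lambda$.
A matrix that preserves a sublattice of prime index $p$ acts on it by
another matrix with the same trace. This is the move behind Linnik's
ergodic method \cite{Lin}. We select the sublattices so that the new
matrix has a long unipotent factor, which provides arithmetic progressions
like those in \cite{KZ}. We then average over $p$ and compare pairs of
primes, in the spirit of K\'atai's criterion \cite{Kat}. The main point is
that this average is close in $L^2$ to a short combination of functions in
which the unipotent factor is separated from the large factors. To prove
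it we combine the greedy decomposition of Frieze and Kannan \cite{FK} with
a Cauchy--Schwarz step that resembles the densification of Conlon, Fox and
Zhao \cite{CFZ}.

The arcs of intermediate size are treated in Section~\ref{sec:inter} and
the major arcs in Section~\ref{sec:proof}. The auxiliary results are
gathered in Section~\ref{sec:prelim}.

\subsection*{Notation and basic definitions}

We put $\Gamma=\SL_2(\Z)$, $G=\SL_2(\R)$, $u=\mat1101$ and
$\e(x)=\exp(2\pi ix)$. For a matrix $\norm{\cdot}$ is the Frobenius norm,
and for a real number it is the distance to $\Z$. The symbol $\E$ stands
for an expectation; on a finite set the uniform measure is meant unless
another one is specified. The letters $c$ and $C$ denote positive
constants which may change from line to line (except when $c$ is a matrix
entry), and $\varepsilon>0$ is arbitrarily small. The parameter $X$ is
large, and
\[
  \Maj(R)=\left\{\frac aq+\xi:\ 1\le q\le R,\ \gcd(a,q)=1,\
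  \abs{\xi}\le\frac RX\right\}\subset\R/\Z .
\]

For a prime $p$ let $S_p$ be the set of the $p+1$ sublattices of index $p$
in the lattice $\Z^2$ of row vectors. The group $\Gamma$ acts on $S_p$
from the right. This action is doubly transitive and factors through
$\SL_2(\Z/p\Z)/\{\pm I\}$. The same holds for the left action on lattices
of column vectors.

\section{Statement of the results}

We shall prove that almost all admissible traces occur with the expected
multiplicity, up to a power of the logarithm.

\begin{theorem}\label{th:mult}
  There is an absolute constant $\delta_0<1$ such that for every finitely
  generated subgroup $\Lambda$ of $\Gamma$ with critical exponent
  $\delta>\delta_0$ there are $c,C>0$ for which
  \[
    \#\{\lambda\in\Lambda:\ \tr\lambda=t,\ \norm{\lambda}\le Ct\}
    \ge t^{2\delta-1}(\log t)^{-C}
  \]
  holds for all admissible $t\in[X,2X]$ with $O_\Lambda(X^{1-c})$
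  exceptions.
\end{theorem}

By \eqref{eq:LP} the exponent $2\delta-1$ is best possible.
Theorem~\ref{th:main} follows by summing over dyadic intervals.

The main step is an estimate in which no subgroup appears. It holds for
arbitrary measures that are sufficiently spread out.

\begin{theorem}\label{th:minor}
  For every $0<\kappa\le2^{-12}$ there is $\eta>0$ with the following
  property. Put $Y=X^\kappa$, $D=X^\eta$ and
  \[
    (Y_0,Y_1,Y_2,Y_3)=(Y^7,\ Y,\ X^{1/2},\ X^{1/2}Y^{-8}).
  \]
  Let $\lambda_0,\dots,\lambda_3$ be independent random elements of
  $\Gamma$ with $\norm{\lambda_j}\le DY_j$, whose laws satisfy
  $\mu_j\le DY_j^{-2}$ pointwise. Put
  $\lambda=\lambda_0\lambda_1\lambda_2\lambda_3$ and suppose that
  $\Prob(\tr\lambda=t)\le D/X$ for all $t$. Then
  \[
    \int_{\theta\notin\Maj(Y^{16})}\abs{\E\e(\theta\tr\lambda)}^2\,d\theta
    \ll_\kappa X^{-1-\eta}.
  \]
\end{theorem}

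\section{Preliminaries}\label{sec:prelim}

\subsection{Averages over norm balls}

We use Selberg's theorem \cite{Sel}: on the functions of mean zero on
$\Gamma(q)\backslash\mathbb{H}$ the spectrum of the Laplacian lies in
$[\frac3{16},\infty)$.

\begin{lemma}\label{le:ball}
  For $R\ge2$ there is a probability measure $b_R$ on $\Gamma$, supported
  on $\norm{\gamma}\ll R$, such that $b_R(\gamma)\gg R^{-2}$ for
  $\norm{\gamma}\le R$ and such that the following holds.
  \begin{enumerate}
  \item If a unitary representation $\pi$ of $\Gamma$ is trivial on $-I$
    and on some $\Gamma(q)$ and has no invariant vector, then
    $\norm{\pi(b_R)}\ll R^{-1/2}$.
  \item Convolution with $b_R$ has norm $\ll R^{-1}\log R$ on
    $\ell^2(\Gamma)$.
  \end{enumerate}
  The implied constants are absolute.
\end{lemma}
\begin{proof}
  Let $\mathcal D$ be the hyperbolic disc of radius $1$ around $i$, and
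  let $k(z,z')$ be the indicator function of $d(z,z')\le2\log R+2$. Put
  $w(\gamma)=\int_{\mathcal D}\int_{\mathcal D}k(z,\gamma z')\,dz\,dz'$.
  Since $\norm{\gamma}^2=2\cosh d(i,\gamma i)$, the total mass of $w$ is
  $\asymp R^2$, and the normalization $b_R$ of $w$ has the stated support
  and size.

  To a vector $v$ we attach the equivariant function
  $f_v(z)=\sum_\gamma\one_{\mathcal D}(\gamma^{-1}z)\pi(\gamma)v$, whose
  $L^2$ norm on $\Gamma\backslash\mathbb{H}$ is $\ll\norm{v}$. By
  unfolding, $\langle k*f_v,f_{v'}\rangle$ is a constant multiple of
  $\sum_\gamma w(\gamma)\langle\pi(\gamma)v,v'\rangle$. The spherical
  transform of $k$ is $O(R^{3/2})$ on $[\frac3{16},\infty)$, which gives
  (1). It is $O(R\log R)$ on the spectrum $[\frac14,\infty)$ of
  $L^2(\mathbb{H})$. This gives (2) for even functions on $\Gamma$, and
  odd functions are annihilated by $b_R$.
\end{proof}

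Suppose that $\Gamma$ acts transitively on a set $\mathcal O$ through some
$\SL_2(\Z/q\Z)/\{\pm I\}$ and that $\gamma$ has law $b_R$. Then (1) gives
\begin{equation}\label{eq:equi}
  \Prob(s\gamma=s')=\abs{\mathcal O}^{-1}+O(R^{-1/2})
  \qquad(s,s'\in\mathcal O).
\end{equation}
The next consequence is useful even if $R$ is much smaller than the
modulus.

\begin{lemma}\label{le:mix}
  Let $p\ne p'$ be primes, and let $\Psi,\Psi'$ be functions on
  $S_p^2\times S_{p'}$ which are $O(1)$ and have mean zero in the last
  variable. Let $\gamma=h\gamma_1$, where $h\in\Gamma$ is fixed and
  $\gamma_1$ has law $b_R$. Then
  \[
    \E_{\gamma}\E_{\mathbf s\in S_p^2}
    \abs{\E_{z\in S_{p'}}\Psi(\mathbf s,z)\Psi'(\mathbf s\gamma,z\gamma)}^2
    \ll R^{-1/2}+1/p'.
  \]
\end{lemma}
\begin{proof}
  For $x=(\mathbf s,z_1,z_2)$ put
  $\Phi(x)=\Psi(\mathbf s,z_1)\overline{\Psi(\mathbf s,z_2)}$, and define
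  $\Phi'$ in the same way. The left hand side is
  $\E_\gamma\E_x\Phi(x)\Phi'(x\gamma)$. By Lemma~\ref{le:ball} it is at
  most $\norm{\Pi\Phi}_2\norm{\Pi\Phi'}_2+O(R^{-1/2})$, where $\Pi$ is the
  projection on the $\Gamma$-invariant functions. Now $\Gamma$ maps onto
  $\SL_2(\Z/p\Z)\times\SL_2(\Z/p'\Z)$. The average of $\Phi$ over the
  second factor is $O(1)$ for $z_1=z_2$. By double transitivity and the
  mean zero condition it is $O(1/p')$ for $z_1\ne z_2$. Thus
  $\norm{\Pi\Phi}_2^2\ll1/p'$, and likewise for $\Phi'$.
\end{proof}

\subsection{Traces along unipotent lines}

If $\gamma$ has trace $t$ and lower left entry $c$, then
$\tr(u^k\gamma)=t+kc$. We first show that the pair $(t,c)$ is usually well
spread.

\begin{lemma}\label{le:spread}
  Let $\gamma_1,\gamma_2,\gamma_3$ be independent with laws
  $b_{R_1},b_{R_2},b_{R_3}$, and let $Z\asymp R_1R_2R_3$. Let
  $\varpi(t,c)$ be the probability that $\gamma_1\gamma_2\gamma_3$ has
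  trace $t$ and lower left entry $c$. For $\Theta\ge1$ the pairs with
  $\varpi(t,c)>\Theta Z^{-2}$ have total probability
  $\ll\Theta^{-1/3}Z^\varepsilon$.
\end{lemma}
\begin{proof}
  Let $r(t,c)$ count the matrices $\mat abcd\in\Gamma$ of norm $O(Z)$ and
  trace $t$. Let $c\ne0$ and let $f(c)^2$ be the largest square dividing
  $c$. The congruence $a(t-a)\equiv1\bmod c$ has
  $\ll\abs c^\varepsilon f(c)$ solutions, so that
  $r(t,c)\ll Z^{1+\varepsilon}f(c)/\abs c$. Moreover
  $\sum_tr(t,c)\ll\sum_{d\ll Z}Z/\max(\abs c,\abs d)\ll Z\log Z$. The
  value $c=0$ contributes $O(Z^2)$ to $\sum r^2$. Since
  $\sum_{c\le Z}f(c)/c\ll\log^2Z$, we get $\sum r^2\ll Z^{2+\varepsilon}$.

  By Lemma~\ref{le:ball} the law $h$ of $\gamma_1\gamma_2\gamma_3$
  satisfies $\sum h^2\ll Z^{-2+\varepsilon}$. The Cauchy--Schwarz
  inequality on each fibre and then H\"older's inequality give
  \[
    \sum\varpi^{4/3}\le\Bigl(\sum r^2\Bigr)^{1/3}\Bigl(\sum h^2\Bigr)^{2/3}
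    \ll Z^{-2/3+\varepsilon}.
  \]
  The probability in question is at most
  $(Z^2/\Theta)^{1/3}\sum\varpi^{4/3}$.
\end{proof}

\begin{lemma}\label{le:lines}
  Let $2\le K\le Z$ and $\beta(n)=\int_0^1b(\theta)\e(n\theta)\,d\theta$,
  where $b\in L^2(\R/\Z)$ vanishes whenever $\norm{h\theta}\le K/Z$ for
  some integer $1\le h\le2K$. Then for all $\abs{f_k}\le1$
  \begin{align}
    \sum_{\abs t,\abs c\le Z}\E_{\abs k\le K}\abs{\beta(t+kc)}^2
    &\ll\frac{Z\log K}{K}\norm\beta_2^2,\label{eq:lines1}\\
    \sum_{\abs t,\abs c\le Z}\abs{\E_{\abs k\le K}f_k\,\beta(t+kc)}^2
    &\ll\frac{Z\log K}{K^2}\norm\beta_2^2.\label{eq:lines2}
  \end{align}
\end{lemma}
\begin{proof}
  We majorize the summation conditions by $W(t)W(c)$, where
  $W(n)=(Z/n)^2\sin^2(\pi n/2Z)$. The Fourier transform $\widehat W$ on
  $\R/\Z$ is supported on $\norm\theta\le1/2Z$. For every $n$ we have
  $\sum_cW(n-kc)W(c)\ll Z/(1+\abs k)$. This gives \eqref{eq:lines1}, and
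  it bounds the diagonal terms in \eqref{eq:lines2}. For $k\ne k'$,
  \[
    \sum_{t,c}W(t)W(c)\beta(t+kc)\overline{\beta(t+k'c)}
    =\iint b(\theta)\overline{b(\theta')}\,
    \widehat W(\theta-\theta')\widehat W(k\theta-k'\theta')\,d\theta\,d\theta'.
  \]
  The last two factors force $\norm{(k-k')\theta}\le K/Z$, so the integral
  vanishes.
\end{proof}

\subsection{Complete exponential sums}

\begin{lemma}\label{le:kloos}
  Let $\Delta$ be a rational $2\times2$ matrix whose entries have least
  common denominator $n$. Then
  \[
    \mathcal K(\Delta):=\E_{g\in\SL_2(\Z/n\Z)}\e(\tr g\Delta)
    \ll n^{-3/2+\varepsilon}.
  \]
  If $n$ is a power of an odd prime, the $\varepsilon$ may be omitted.
\end{lemma}
\begin{proof}
  Multiplying $\Delta$ on both sides by elements of $\Gamma$, we may
  assume that $n\Delta=\mat100m$. The sum over $g$ equals
  \[
    \frac1n\sum_{h,a,b,c,d\bmod n}\e\left(\frac{h(ad-bc-1)+a+md}n\right).
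  \]
  The sum over $a$ forces $hd\equiv-1$, and the sum over $b,c$ then equals
  $n$. What remains is $n$ times the Kloosterman sum $S(1,m;n)$. It is
  classical that $S(1,m;n)\ll n^{1/2+\varepsilon}$, and that
  $\abs{S(1,m;n)}\le2n^{1/2}$ for odd prime powers
  \cite[Chapters 11 and 12]{IK}. Finally $\abs{\SL_2(\Z/n\Z)}\asymp n^3$.
\end{proof}

\subsection{Counting in congruence classes}

In the rest of this section $\Lambda\le\Gamma$ is finitely generated with
$\delta>\frac12$, constants may depend on $\Lambda$, and
$\Lambda_q=\Lambda\cap\Gamma(q)$. Put
$a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. We quote three results, in
which $\mathcal S$ denotes an $L^2$ Sobolev norm of fixed order and
$t\ge0$.
\begin{itemize}
\item[(a)] The Cayley graphs of $\Lambda/\Lambda_q$ ($q\ge1$) with respect
  to a fixed finite symmetric generating set are expanders \cite{BV}.
  Consequently \cite[Theorem 1.2]{BGS2} there is
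  $s_1\in(\frac12,\delta)$ such that, for every $q$, the spectrum of
  $\Lambda_q\backslash\mathbb{H}$ below $s_1(1-s_1)$ consists of the
  simple eigenvalue $\delta(1-\delta)$.
\item[(b)] In a unitary representation of $G$ whose spherical Laplace
  spectrum lies in $[s_1(1-s_1),\infty)$ we have
  $\langle a_tv,v'\rangle\ll e^{(s_1-1+\varepsilon)t}\mathcal S(v)\mathcal S(v')$,
  uniformly in the representation \cite{Rat}.
\item[(c)] There are $c>0$ and non-negative Radon measures $m_1,m_2$ on
  $\pm\Lambda\backslash G$ such that
  \[
    e^{(1-\delta)t}\langle a_tv,v'\rangle
    =m_1(v)m_2(v')+O\bigl(e^{-ct}\mathcal S(v)\mathcal S(v')\bigr)
  \]
  for real smooth $v,v'$ supported in a fixed compact set
  \cite[Theorems 1.2 and 1.4]{MO}.
\end{itemize}

The \emph{coordinates at scale $R$} of $g=\mat abcd\in G$ with $a>0$ are
$(z_1,z_2,r)=(c/a,b/a,a/R)$. Thus
\begin{equation}\label{eq:coord}
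  g=Rr\binom1{z_1}(1,z_2)+\mat000{1/Rr}.
\end{equation}
For a function $\varphi$ on $\R^2\times(0,\infty)$ we write $\varphi_R(g)$
for its value at these coordinates, and $\varphi_R(g)=0$ if $a\le0$. The
following lemma is of a familiar type (see \cite{BKS,MO}). We include the
deduction because we need all moduli.

\begin{lemma}\label{le:count}
  There are $c>0$ and a Radon measure $\sigma$ on $\R^2$, depending only
  on $\Lambda$, such that
  \[
    \frac1{R^{2\delta}}\sum_{\lambda\in\Lambda_q\lambda'}\varphi_R(\lambda)
    =\frac1{[\Lambda:\Lambda_q]}\int\varphi\,d\sigma\,r^{2\delta-1}dr
    +O\bigl(\norm\varphi_{\mathrm{Lip}}R^{-c}\bigr)
  \]
  uniformly for $q\ge1$, $\lambda'\in\Lambda$ and Lipschitz functions
  $\varphi$ supported in a fixed compact set. If $\Lambda=\Gamma$, then
  $\sigma$ is a multiple of Lebesgue measure.
\end{lemma}
\begin{proof}
  Let $\chi$ be a smooth probability density on the $\rho$-neighbourhood
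  of $I\in G$, with Sobolev norm $\ll\rho^{-C}$. Let $k_t$ be the density
  of $ha_th'^{-1}$, where $h,h'$ are independent with density $\chi$. Put
  $v_g(x)=\sum_{\gamma\in\Lambda_q}\chi(g^{-1}\gamma x)$. Unfolding gives
  \[
    \sum_{\lambda\in\Lambda_q\lambda'}k_t(g_1^{-1}\lambda g_2)
    =\int_{\Lambda_q\backslash G}v_{g_1}(x)\,v_{\lambda'g_2}(xa_t)\,dx .
  \]
  We apply (c) to the projections of both functions on
  $L^2(\pm\Lambda\backslash G)$, and (a) and (b) to the orthogonal parts.
  For $g_1,g_2$ in a compact set the integral becomes
  \[
    e^{(\delta-1)t}\bigl([\Lambda:\Lambda_q]^{-1}M_\rho(g_1,g_2)
    +O(\rho^{-C}e^{-ct})\bigr),
  \]
  where $M_\rho\ge0$ is independent of $q$, $\lambda'$ and $t$, and is
  constant if $\Lambda=\Gamma$.

  We take $g_1=\mat10{z_1}1$, $g_2^{-1}=\mat1{z_2}01$ and integrate against
  $\varphi_R(g_1a_tg_2^{-1})$ with respect to the Haar measure
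  $e^tdz_1dz_2dt$. In the variables $(z_1,z_2,t)$ the map
  $g_1a_tg_2^{-1}\mapsto g_1ha_th'^{-1}g_2^{-1}$ is within $O(\rho)$ of
  the identity in $C^1$, uniformly for $t\ge0$. Hence $\lambda$ receives
  the weight $\varphi_R(\lambda)+O(\rho\norm\varphi_{\mathrm{Lip}})$, and
  only $\norm\lambda\ll R$ occurs. By \eqref{eq:LP} we get the asserted
  formula with a measure $\sigma_\rho$ and the error
  $O(\norm\varphi_{\mathrm{Lip}}(\rho+\rho^{-C}R^{-c}))$. Letting
  $R\to\infty$ with $q=1$, we see that the main terms converge as
  $\rho\to0$, with error $O(\rho\norm\varphi_{\mathrm{Lip}})$. It remains
  to take for $\rho$ a small negative power of $R$.
\end{proof}

\subsection{Matrices with positive entries}

By reduction theory every element of $\Gamma$ of trace $>2$ is conjugate
in $\Gamma$ to a matrix with positive entries. Theorem~\ref{th:mult} is
invariant under conjugation, so we assume from now on that $\Lambda$
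contains such a matrix $\lambda_+$.

\begin{lemma}\label{le:pos}
  There is $B\ge1$ such that, for large $R$, the set $\Lambda^+(R)$ of the
  elements of $\Lambda$ with all entries in $[R/B,BR]$ has
  $\asymp R^{2\delta}$ elements.

  Moreover, a matrix has only $O(1)$ factorizations $gg'$ in $\Gamma$ such
  that the entries of $g$ are positive and $\asymp R$ and those of $g'$
  are non-negative.
\end{lemma}
\begin{proof}
  Suitably normalized powers of $\lambda_+$ tend to $vw$, where $v$ is a
  positive column and $w$ a positive row. The rows $wh$ ($h\in\Lambda$) do
  not lie in a closed half-plane. Otherwise their dual cone would be a
  non-trivial invariant convex cone, and $\Lambda$ would be elementary.
  Also the columns $h'v$ span $\R^2$. By compactness there is a finite set
  $\mathcal H\subset\Lambda$ with
  $\max_{h,h'\in\mathcal H}wh\lambda h'v\gg\norm\lambda$ for all
  $\lambda$. For a large fixed $j$ and the maximizing $h,h'$, all entries
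  of $\lambda_+^jh\lambda h'\lambda_+^j$ are positive and
  $\asymp\norm\lambda$. The first assertion now follows from
  \eqref{eq:LP}.

  The non-negative matrices in $\Gamma$ form a free monoid. So if $g$ and
  $\widetilde g$ are two possible first factors, then $\widetilde g=gh$ or
  $g=\widetilde gh$ with a non-negative $h$, and the entries of $h$ are
  bounded.
\end{proof}

\subsection{The singular series}

By strong approximation \cite{MVW} the closure of $\Lambda$ in
$\prod_p\SL_2(\Z_p)$ is open. It has the form
$\mathcal U\times\prod_{p\nmid M}\SL_2(\Z_p)$, and we may assume that $M$
is divisible by all primes up to a large absolute constant.

\begin{lemma}\label{le:bad}
  The admissible integers form a finite union of residue classes. For
  admissible $t$ and large $k$, the proportion of
  $\lambda\in\Lambda/\Lambda_{M^k}$ with $\tr\lambda\equiv t\bmod M^k$ is
  $\gg M^{-k}$.
\end{lemma}
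\begin{proof}
  Every element of $\tr\mathcal U$ is the trace of some $g\in\mathcal U$
  with no component equal to $\pm I$, because such a component may be
  replaced by a nearby matrix $\pm u^j$. The trace is a submersion at $g$.
  Hence the image of the Haar measure of $\mathcal U$ dominates a positive
  multiple of the additive Haar measure on a neighbourhood of $\tr g$.
  Both claims follow from the compactness of $\tr\mathcal U$.
\end{proof}

For $\gcd(q,M)=1$ we put
\[
  A_q(t)=\sum_{\substack{a\bmod q\\\gcd(a,q)=1}}
  \mathcal K\Bigl(\frac aqI\Bigr)\e\Bigl(-\frac{at}q\Bigr),
\]
and $A_q(t)=0$ for the other $q$. This is real and multiplicative in $q$.

\begin{lemma}\label{le:good}
  For $R\ge3$ we have $\abs{\sum_{q\le R}A_q(t)}\gg(\log R)^{-C}$ for all
  $t\in[X,2X]$ with $O(XR^{-1/5}+R^C)$ exceptions.
\end{lemma}
\begin{proof}
  Let $p\nmid M$. There are $p^2+O(p)$ matrices of trace $t$ in
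  $\SL_2(\Z/p\Z)$, so $A_p(t)\ll1/p$. For $j\ge2$ we have
  $A_{p^j}(t)\ll p^{-j/2}$ by Lemma~\ref{le:kloos}, and $A_{p^j}(t)=0$ for
  $p\nmid t^2-4$ by Hensel's lemma. Thus
  $\alpha_p(z)=\sum_{j\ge1}\abs{A_{p^j}(t)}z^j$ satisfies
  \[
    \alpha_p(1)\ll p^{-1},\qquad
    \alpha_p(p^{1/10})\ll p^{-9/10}+p^{-4/5}\one_{p\mid t^2-4}.
  \]
  Let $B_q(t)$ be the Dirichlet inverse of $q\mapsto A_q(t)$. Then
  \[
    \sum_{q\le R}\abs{B_q(t)}\le\prod_{p\le R}(1-\alpha_p(1))^{-1}
    \ll(\log R)^C,
    \qquad
    \sum_{q\le R}A_q\sum_{q\le R}B_q=1+\sum_{R<n\le R^2}C_n,
  \]
  where $C_n=\sum A_qB_{q'}$ is summed over $qq'=n$ with $q,q'\le R$.

  The function $C_n$ has period $n$ in $t$. It is majorized by the
  multiplicative function of $n$ with Euler factors
  $(1+\alpha_p)/(1-\alpha_p)$. Since $B_p=-A_p$ has mean zero, $C_nC_{n'}$
  has mean zero if some prime divides $nn'$ exactly once. In the other
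  terms we insert the factor $(nn'/R^2)^{1/10}\ge1$. This bounds the mean
  square of $\sum_{R<n\le R^2}C_n$ over a full period by
  \[
    R^{-1/5}\prod_p\bigl(1+O(p^{-9/5})\bigr)\ll R^{-1/5}.
  \]
  Summing each $C_nC_{n'}$ over $[X,2X]$ instead causes a total error
  $O(R^C)$. Hence $\abs{\sum_{R<n\le R^2}C_n(t)}\le\frac12$ outside an
  exceptional set of the stated size.
\end{proof}

\section{The minor arcs}\label{sec:minor}

In this section we prove Theorem~\ref{th:minor}. Implied constants may
depend on $\kappa$ and $\eta$, but every exponent in an expression
$D^{O(1)}$ is absolute. We take $\eta$ small in terms of $\kappa$. By
duality it is enough to show that
\begin{equation}\label{eq:goal}
  \E\beta(\tr\lambda)\ll D^{-1/2}
\end{equation}
for every $\beta(n)=\int_0^1b(\theta)\e(n\theta)\,d\theta$ such that $b=0$
on $\Maj(Y^{16})$ and $\norm\beta_2^2=X$. Note that
$\E\abs{\beta(\tr\lambda)}^2\le D$.

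\subsection{Passing to invariant sublattices}

Let $\mathcal P$ be the set of primes in $(Y^{32},2Y^{32}]$ and let
$p\in\mathcal P$. A primitive column vector $v$ lies in exactly one lattice
of index $p$, namely $L_v=\Z v+p\Z^2$. If
$\frac14\sqrt p\le\abs v<\sqrt p$, then $L_v$ determines $v$ up to sign,
since two independent vectors of $L_v$ have determinant at least $p$ in
absolute value. For such $v$ we fix a basis matrix $A(v)$ of $L_v$ with
first column $v$, determinant $p$ and norm $\ll\sqrt p$.

Let $N$ be the larger singular value of $\lambda_0$. In suitable
orthonormal coordinates $\abs{\lambda_0^{-1}v}^2=N^2v_1^2+N^{-2}v_2^2$. Let
$V=V_p(\lambda_0)$ be the set of primitive integer vectors with
$Nv_1,v_2\in[\frac14\sqrt p,\frac12\sqrt p]$. For $v\in V$ both $\abs v$
and $\abs{\lambda_0^{-1}v}$ lie in $[\frac14\sqrt p,\sqrt p)$, and the
lattices $L_v$ are distinct. By M\"obius inversion
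\[
  \abs V=\frac6{\pi^2}\,\frac p{16N}+O(\sqrt p\log p)\gg\frac p{DY_0}.
\]
We introduce the weights
\[
  \nu_p=\frac{p+1}{\abs V}\,\#\{v\in V:\ \lambda L_v=L_v\},
  \qquad \nu=\E_{p\in\mathcal P}\nu_p .
\]

Fix $\lambda_0,\lambda_1,\lambda_2$ and suppose for a moment that
$\lambda_3$ has law $b_{DY_3}$. Then \eqref{eq:equi} holds with error
$O(X^{-1/5})$, while $p\le2X^{1/128}$. It gives $\E\nu_p=1+O(Y^{-1})$,
$\E\nu_p\nu_{p'}=1+O(Y^{-1})$ for $p\ne p'$, and $\E\nu_p^2\ll DY_0$. As
$\mu_3\ll D^3b_{DY_3}$, it follows for the original laws that
\begin{equation}\label{eq:var}
  \E(\nu-1)^2\ll D^{O(1)}Y^{-1}.
\end{equation}

Consider a term $(p,v)$ of $\nu$. Put $L_0=L_v$ and
$L_{j+1}=\lambda_j^{-1}L_j$, so that $L_4=L_0$. Let $H=D^{C_1}$. We call a
lattice of index $p$ \emph{balanced} if its non-zero vectors have length at
least $\sqrt p/H$. All but $O(p/H^2)$ lattices are balanced. For each
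balanced lattice we fix a basis matrix of determinant $p$ and norm
$\ll H\sqrt p$.

We claim that the terms for which $L_2$ or $L_3$ is not balanced contribute
\begin{equation}\label{eq:unbal}
  \ll D^{O(1)}H^{-2}
\end{equation}
to $\E\nu$, with an exponent independent of $C_1$. Indeed, the condition
$L_4=L_0$ has probability $\ll D^{O(1)}/p$ with respect to $\lambda_3$,
which compensates the factor $p+1$. Given $\lambda_1$ and $\lambda_2$,
there are $O(p/H^2)$ unwanted values of $L_1$. Each of them determines
$v'=\lambda_0^{-1}v$ up to sign. The matrix $A(v)^{-1}\lambda_0A(v')$ lies
in $\Gamma$ and fixes the first basis vector, so
\begin{equation}\label{eq:unip}
  A(v)^{-1}\lambda_0A(v')=u^k,\qquad\abs k\le K:=CDY_0 .
\end{equation}
Given $v'$ and $k$, the matrix $A(v)$ lies in the coset
$\Gamma A(v')u^{-k}$, which has $O(1)$ elements of norm $\ll\sqrt p$. Thus
a value of $L_1$ arises from $O(K)$ pairs $(\lambda_0,v)$. Each pair has
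weight $\mu_0(\lambda_0)/\abs V\ll D^2/(pY_0)$, and \eqref{eq:unbal}
follows. We fix the absolute constant $C_1$ so that \eqref{eq:unbal} is
$O(D^{-2})$.

\subsection{Reduction to sums over fixed points}

For each of the remaining terms let $A_0=A_4=A(v)$ and $A_1=A(v')$, and let
$A_2,A_3$ be the chosen bases of $L_2,L_3$. The matrices
$\gamma_j=A_j^{-1}\lambda_jA_{j+1}$ belong to $\Gamma$ and satisfy
\[
  \gamma_0=u^k,\qquad
  \norm{\gamma_j}\le R_j:=CDH^2Y_j\quad(1\le j\le3),\qquad
  \tr\lambda=\tr(u^k\gamma_1\gamma_2\gamma_3).
\]
Let $\Omega$ be the probability space on which $k$ is uniform on
$\abs k\le K$, the matrix $\gamma_j$ has law $b_{R_j}$, and all four
variables are independent. We abbreviate
\[
  \omega=(k,\gamma_1),\qquad\gamma=u^k\gamma_1 .
\]

We now use $(p,k,\gamma_1,\gamma_2,\gamma_3,A_0,\dots,A_3)$ as summation
variables. They determine $v$ and $\lambda_j=A_j\gamma_jA_{j+1}^{-1}$. Let
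$s_j\in S_p$ be the lattice spanned by the rows of $A_j$. Then
$\lambda_j\in\Gamma$ if and only if $s_j\gamma_j=s_{j+1}$, and these four
conditions imply $\lambda A_0\Z^2=A_0\Z^2$. Every other condition
($v\in V_p(\lambda_0)$, or that $A_j$ is the chosen basis) and every weight
involves only one triple $(A_j,\gamma_j,A_{j+1})$. An element of $S_p$ is
the row lattice of $O(H^4)$ matrices of determinant $p$ and norm
$\ll H\sqrt p$. We number these matrices and fix the numbers of
$A_0,\dots,A_3$, so that $A_j$ becomes a function of $s_j$. Finally,
\[
  \mu_0(\lambda_0)\frac{p+1}{\abs V}\ll\frac{D^{O(1)}}K,\qquad
  \mu_j(\lambda_j)\ll D^{O(1)}b_{R_j}(\gamma_j)\quad(1\le j\le3).
\]
Consequently, for any function $\mathcal B$ on $\Omega$, the sum of
$\mathcal B(k,\gamma_1,\gamma_2,\gamma_3)$ over the remaining terms of
$\E\nu$, with their weights, is
\begin{equation}\label{eq:transfer}
  \ll D^{O(1)}\max_F\abs{\E_\Omega\mathcal BF}.
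\end{equation}
Here $F$ runs over the functions
\[
  F=\E_{p\in\mathcal P}
  \sum_{\substack{s\in S_p\\s\gamma\gamma_2\gamma_3=s}}
  w_1(\omega,s)\,w_2(\gamma_2,s\gamma)\,w_3(\gamma_3,s\gamma\gamma_2)
\]
with $\abs{w_j}\le1$, where the $w_j$ may depend on $p$.

With respect to $\gamma_3$, \eqref{eq:equi} shows that one given point of
$S_p$ is fixed with probability $O(1/p)$, and two given points with
probability $O(1/p^2)$. Therefore, for any function $r$ on $S_p$,
\begin{equation}\label{eq:diag}
  \E_{\gamma_3}\Bigl(\sum_{s\gamma\gamma_2\gamma_3=s}\abs{r(s)}\Bigr)^2
  \ll\E_s\abs{r(s)}^2 .
\end{equation}
In particular $\norm F_2\ll1$.

Let $t$ and $c$ be the trace and the lower left entry of
$\gamma_1\gamma_2\gamma_3$. We have $\abs t,\abs c\le Z:=CR_1R_2R_3$ and
$Z\ge X/Y_0$. Let $\Theta=D^{C_2}$, and call
$(\gamma_1,\gamma_2,\gamma_3)$ \emph{good} if
$\varpi(t,c)\le\Theta Z^{-2}$. By \eqref{eq:transfer}, the Cauchy--Schwarz
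inequality and Lemma~\ref{le:spread}, the other triples contribute
$\ll D^{O(1)}\Theta^{-1/6}$ to $\E\nu$. We fix $C_2$ so that this is
$O(D^{-2})$.

Let $\nu^*$ be the part of $\nu$ formed by the terms with balanced lattices
and a good triple. Since $0\le\nu-\nu^*\le\nu$, we have
$(\nu-\nu^*)^2\le2(\nu-\nu^*)+4(\nu-1)^2$. Together with \eqref{eq:var}
this gives $\E(\nu^*-1)^2\ll D^{-2}$. We conclude that
\begin{equation}\label{eq:reduction}
  \E\beta(\tr\lambda)\ll D^{-1/2}+D^{O(1)}\max_F\abs{\E_\Omega\mathcal BF},
  \qquad \mathcal B=\beta(t+kc)\one_{\mathrm{good}} .
\end{equation}
For small $\eta$ we have $2K\le Y^8$ and $K/Z\le Y^{15}/X$, so
Lemma~\ref{le:lines} applies to $\beta$. As $KZ\ge X$, the bound
\eqref{eq:lines1} yields
\begin{equation}\label{eq:B}
  \norm{\mathcal B}_2^2\ll\Theta\log X\ll D^{O(1)}.
\end{equation}

\subsection{Decomposition of $F$}

Let $0<\tau<1$. For each $p$ we start with $r=w_1$ and repeat the following
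step. Suppose that there are functions $\phi,\phi'$ on $S_p$, bounded by
$1$, such that
\[
  f(\omega)=\E_sr(\omega,s)\overline{\phi(s)\phi'(s\gamma)}
\]
satisfies $\E_\omega\abs f^2>\tau^2$. Then we subtract
$f(\omega)\phi(s)\phi'(s\gamma)$ from $r$. For every $\omega$ this lowers
$\E_s\abs{r(\omega,s)}^2$ by at least $\abs{f(\omega)}^2$. So the process
stops after at most $\tau^{-2}$ steps, and we obtain
\[
  w_1(\omega,s)=r_p(\omega,s)
  +\sum_{j\le\tau^{-2}}f_{p,j}(\omega)\phi_{p,j}(s)\phi'_{p,j}(s\gamma).
\]
Here $\abs{f_{p,j}}\le1$, $\E_s\abs{r_p(\omega,s)}^2\le1$ for every
$\omega$, and
\begin{equation}\label{eq:regular}
  \E_\omega\abs{\E_sr_p(\omega,s)\phi(s)\phi'(s\gamma)}^2\le\tau^2
  \qquad\text{whenever }\abs\phi,\abs{\phi'}\le1 .
\end{equation}

For a family of kernels $a_p(\omega;s,s')$ we write
\[
  F[a]=\E_{p\in\mathcal P}\sum_{s,s'\in S_p}a_p(\omega;s,s')\,
  w_2(\gamma_2,s')\,w_3(\gamma_3,s'\gamma_2)\,\one_{s'\gamma_2\gamma_3=s}.
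\]
Then $F=F_1+\sum_jF_{2,j}+\sum_jF_{3,j}$, where the three types of terms
have the kernels
\begin{align*}
  F_1:&\quad r_p(\omega,s)\one_{s\gamma=s'},\\
  F_{2,j}:&\quad f_{p,j}(\omega)\phi_{p,j}(s)\phi'_{p,j}(s')
    \Bigl(\one_{s\gamma=s'}-\frac1{p+1}\Bigr),\\
  F_{3,j}:&\quad f_{p,j}(\omega)\phi_{p,j}(s)\phi'_{p,j}(s')\,\frac1{p+1}.
\end{align*}

\subsection{Upper bounds for $F_1$ and $F_{2,j}$}

We expand $\norm{F[a]}_2^2$ as an average over $p$ and $p'$. For both types
of kernels the terms $p=p'$ contribute $O(1/\abs{\mathcal P})$, by
\eqref{eq:diag}. Let $p\ne p'$ and $n=(p+1)(p'+1)$. The average over
$\gamma_2$ and $\gamma_3$ produces the product $M_2M_3$ of the $n\times n$
matrices
\[
  M_j\bigl((s,z),(s^*,z^*)\bigr)
  =\E_{\gamma_j}w_j(\gamma_j,s)\overline{w_j(\gamma_j,z)}\,
  \one_{(s\gamma_j,z\gamma_j)=(s^*,z^*)},
\]
indexed by $S_p\times S_{p'}$. By \eqref{eq:equi} their entries are at most
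$2/n$ in modulus. Hence $M_2M_3((s',z'),(s,z))$ is $4/n$ times an average,
over the middle index, of products $\psi'(s',z')\psi(s,z)$ with
$\abs\psi,\abs{\psi'}\le1$. It follows that
$\norm{F[a]}_2^2\ll\abs{\mathcal P}^{-1}+\max\abs T$, where the maximum is
over $p\ne p'$, $\psi$, $\psi'$ and
\[
  T=\E_\omega\frac1n\sum_{s,s',z,z'}a_p(\omega;s,s')
  \overline{a_{p'}(\omega;z,z')}\,\psi(s,z)\psi'(s',z').
\]

For $F_1$ we have
$T=\E_{\omega,s,z}r_p(\omega,s)\overline{r_{p'}(\omega,z)}
\psi(s,z)\psi'(s\gamma,z\gamma)$. The Cauchy--Schwarz inequality in
$(\omega,z)$ removes $r_{p'}$ and gives
\[
  \abs T^2\le\E_\omega\E_{\mathbf s=(s_1,s_2)}
  r_p(\omega,s_1)\overline{r_p(\omega,s_2)}\,
  \E_z\Psi(\mathbf s,z)\Psi'(\mathbf s\gamma,z\gamma),
\]
where $\Psi(\mathbf s,z)=\psi(s_1,z)\overline{\psi(s_2,z)}$ and $\Psi'$ is
defined likewise. We subtract from $\Psi$ and $\Psi'$ their means in $z$
and apply Lemma~\ref{le:mix}. It shows that the inner average differs from
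$\E_z\Psi(\mathbf s,z)\,\E_{z'}\Psi'(\mathbf s\gamma,z')$ by a function of
$(\omega,\mathbf s)$ of $L^2$ norm $O(Y^{-1/4})$. The product
$r_p(\omega,s_1)\overline{r_p(\omega,s_2)}$ has $L^2$ norm at most $1$.
Therefore
\[
  \abs T^2\le\E_{z,z'}\E_\omega
  \abs{\E_sr_p(\omega,s)\psi(s,z)\psi'(s\gamma,z')}^2+O(Y^{-1/4}).
\]
Now $z'$ no longer depends on $\omega$, so \eqref{eq:regular} bounds the
first term by $\tau^2$. We obtain
\begin{equation}\label{eq:F1}
  \norm{F_1}_2\ll\tau^{1/2}+Y^{-1/16}.
\end{equation}

For $F_{2,j}$ we absorb the factors $\phi$ and $\phi'$ in $\psi$ and
$\psi'$. The terms $-1/(p+1)$ and $-1/(p'+1)$ have the effect of replacing
$\psi,\psi'$ by their projections $\Psi,\Psi'$ on the functions with mean
zero in each variable. Thus
$\abs T\le\E_\omega\abs{\E_{s,z}\Psi(s,z)\Psi'(s\gamma,z\gamma)}$, which is
$O(Y^{-1/4})$ by Lemma~\ref{le:mix}. This gives
\begin{equation}\label{eq:F2}
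  \norm{F_{2,j}}_2\ll Y^{-1/8}.
\end{equation}

\subsection{Upper bound for the contribution of $F_{3,j}$}

By its definition $F_{3,j}$ is the average over $p$ of the product of
$f_{p,j}(k,\gamma_1)$ and a function of $(\gamma_2,\gamma_3)$ bounded by
$1$. So there is a function $f$ with $\abs f\le1$ such that
\[
  \abs{\E_\Omega\mathcal BF_{3,j}}^2
  \le\E_{\gamma_1,\gamma_2,\gamma_3}\one_{\mathrm{good}}
  \abs{\E_kf(k,\gamma_1)\beta(t+kc)}^2 .
\]
The matrix $\gamma_1$ takes $O(R_1^2)$ values, and each good value of
$(\gamma_1,t,c)$ has probability at most $\Theta Z^{-2}$. By
\eqref{eq:lines2},
\begin{equation}\label{eq:F3}
  \abs{\E_\Omega\mathcal BF_{3,j}}^2
  \ll R_1^2\,\frac\Theta{Z^2}\,\frac{Z\log K}{K^2}\,X\ll D^{O(1)}Y^{-5}.
\end{equation}

\subsection{Choice of the parameters}

We take $\tau=Y^{-1/20}$. The estimates \eqref{eq:B}, \eqref{eq:F1},
\eqref{eq:F2} and \eqref{eq:F3} give
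\[
  \E_\Omega\mathcal BF\ll D^{O(1)}
  \bigl(\tau^{1/2}+Y^{-1/16}+\tau^{-2}Y^{-1/8}+\tau^{-2}Y^{-5/2}\bigr)
  \ll D^{O(1)}Y^{-1/40}.
\]
If $\eta$ is a sufficiently small multiple of $\kappa$, then
\eqref{eq:reduction} implies \eqref{eq:goal}. This proves
Theorem~\ref{th:minor}.

\section{The intermediate arcs}\label{sec:inter}

\subsection{Construction of the exponential sum}

Let $J$ be a large integer, to be chosen in terms of $\Lambda$. From now on
implied constants may depend on $\Lambda$ and $J$. We put
\[
  X_j=X^{2^{-j}}\quad(1\le j\le J),\qquad X_{J+1}=X_J,
\]
so that $X_1\cdots X_{J+1}=X$. Let $x_1,\dots,x_{J+1}$ be independent
random elements of $\Lambda$. For $j\ge2$ the element $x_j$ is uniform on
$\Lambda^+(X_j)$. The law of $x_1$ is proportional to
$\chi_0(z_1)\chi_0(z_2)\chi_1(r)$ in the coordinates at scale $X_1$. Here
$\chi_0,\chi_1\ge0$ are smooth with compact support in $(0,\infty)$,
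$\chi_0=1$ on $[B^{-2},B^2]$, and $\chi_1=1$ on $[1/B',B']$ for a large
constant $B'\ge B$. We define
\[
  m(t)=\Prob\bigl(\tr(x_1\cdots x_{J+1})=t\bigr),\qquad
  S(\theta)=\sum_tm(t)\e(t\theta).
\]

The entries of $x_i\cdots x_j$ are positive and $\asymp X_i\cdots X_j$. By
Lemma~\ref{le:pos},
\begin{equation}\label{eq:atom}
  \Prob(x_i\cdots x_j=g)\ll(X_i\cdots X_j)^{-2\delta}\qquad(g\in\Gamma).
\end{equation}
By the divisor bound, $\Gamma$ has $O(X^{1+\varepsilon})$ positive matrices
of a given trace $t\ll X$. Hence
\begin{equation}\label{eq:sup}
  m(t)\ll X^{1-2\delta+\varepsilon}.
\end{equation}

The exponent $c$ in Lemma~\ref{le:count} depends on $\Lambda$, while
$\delta_0$ has to be absolute. In this section we therefore use that lemma
only for the full group $\Gamma$.

\subsection{Reduction to two factors}

Let $C_3$ be a large absolute constant. For $Q,T\ge1$ let $\mathfrak N$ be
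the set of the points $\theta=a/q+\xi$ with $\gcd(a,q)=1$, $Q\le q<2Q$ and
$T\le1+\abs\xi X<2T$. We assume that $R=\max(Q,T)$ satisfies
\begin{equation}\label{eq:range}
  X_J/2\le R\le X^{1/(8C_3)}.
\end{equation}
Then there is $2\le j<J$ such that $U=X_{j+1}$ lies in
$[R^{C_3},R^{2C_3}]$. We write $x=x_j$ and $y=x_{j+1}$, and we let $h$ be
the product of the other factors in cyclic order. The entries of $x$, $y$,
$h$ have the orders $U^2$, $U$, $X/U^3$. By convexity it suffices to bound
\[
  I=\int_{\mathfrak N}\abs{\E_{x,y}\e(\theta\tr xyh)}^2d\theta
\]
for each fixed $h$.

The laws of $x$ and $y$ are $\ll U^{-4\delta}\varphi_{U^2}$ and
$\ll U^{-2\delta}\varphi_U$ on $\Gamma$, for a fixed smooth $\varphi\ge0$
with compact support in $(0,\infty)^3$. We write
$I^{1/2}=\int_{\mathfrak N}b(\theta)\E_{x,y}\e(\theta\tr xyh)\,d\theta$
with $\norm b_2=1$, apply the Cauchy--Schwarz inequality in $x$, and use
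$2\abs{b(\theta)b(\theta')}\le\abs{b(\theta)}^2+\abs{b(\theta')}^2$. With
an independent copy $y'$ of $y$ this gives
\begin{equation}\label{eq:schur}
  I\ll U^{4(1-\delta)}\max_{\theta,y}\int_{\mathfrak N}
  \E_{y'}\abs{\mathcal G}\,d\theta',\qquad
  \mathcal G=\frac1{U^4}\sum_{g\in\Gamma}\varphi_{U^2}(g)
  \e\bigl(\tr g(\theta y-\theta'y')h\bigr).
\end{equation}

\subsection{Upper bounds for $\mathcal G$}

Let $\theta'=a'/q'+\xi'$ and $\ell=\operatorname{lcm}(q,q')$, and put
\[
  \Delta=\frac aqy-\frac{a'}{q'}y',\qquad N=U^2(\xi y-\xi'y')h,
\]
so that $\norm N\ll T$. We split the sum over $g$ into classes modulo
$\ell$ and apply \eqref{eq:coord} and Lemma~\ref{le:count}. If $C_3$ is
large enough, we get
\[
  \mathcal G\ll\abs{\mathcal K(\Delta)}
  \abs{\int\varphi\,\e\Bigl(r\,(1,z_2)N\binom1{z_1}\Bigr)r\,dr\,dz_1dz_2}
  +R^{-10}.
\]
The phase is linear in the variables $(r,rz_2)$. Integration by parts in
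these variables bounds the integral by
\[
  \int_{z_1\asymp1}\bigl(1+U^2\abs{\xi yv-\xi'y'v}\bigr)^{-3}dz_1,
  \qquad v=h\binom1{z_1}.
\]

Next we average over $y'$, again by Lemma~\ref{le:count}. Up to a factor
$U^{2(1-\delta)}$ and an error $O(R^{-10})$, the residue of $y'$ modulo
$q'$ may be taken uniform and independent of the coordinates
$(z_1',z_2',r')$ of $y'$, which have a bounded density. Let $T\ge2$, so
that $\abs{\xi'}\asymp T/X$. The entries of $v$ are positive and
$\asymp X/U^3$. By \eqref{eq:coord} the vector $U^2\xi'y'v$ equals, up to
$O(1)$, the vector $\binom{r'}{r'z_1'}$ multiplied by a factor of size
$\asymp T$ that does not depend on $(r',z_1')$. Hence the archimedean
factor has mean $O(T^{-2})$. For $T<2$ this is trivial.

The denominator of $\Delta$ is $\ell/d$ for some $d\mid\ell$. A prime
factor of $d$ divides $q$ and $q'$ to the same power. The congruence
$\ell\Delta\equiv0\bmod d$ therefore determines $y'$ modulo $d$, and it has
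probability $O(d^{-3})$. By Lemma~\ref{le:kloos} the mean of
$\abs{\mathcal K(\Delta)}$ is
\[
  \ll\sum_{d\mid\ell}d^{-3}(\ell/d)^{-3/2+\varepsilon}
  \ll\ell^{-3/2+\varepsilon}.
\]
Grouping the $q'$ according to $d=\gcd(q,q')$, we also find
\[
  \sum_{q',a'}\ell^{-3/2}\ll\sum_{d\mid q}\frac{Q^2}d
  \Bigl(\frac d{Q^2}\Bigr)^{3/2}\ll Q^{-1/2+\varepsilon}.
\]
The variable $\xi'$ ranges over a set of measure $O(T/X)$. So
\eqref{eq:schur} becomes
$I\ll X^{-1}U^{6(1-\delta)}T^{-1}Q^{-1/2+\varepsilon}$, and we have shown
the following.

\begin{proposition}\label{pr:inter}
  If $12C_3(1-\delta)\le\frac15$, then in the range \eqref{eq:range}
  \[
    \int_{\mathfrak N}\abs{S(\theta)}^2d\theta\ll X^{-1}R^{-1/4}.
  \]
\end{proposition}

\section{Proof of the main results}\label{sec:proof}

We fix an absolute integer $i\ge12$ with $2^i>128C_3$. Let $\kappa=2^{-i}$
and $Y=X^\kappa$, and let $\eta$ be given by Theorem~\ref{th:minor}. We
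choose $\delta_0\in(\frac12,1)$ so that $3(1-\delta_0)\le\eta$ and
$12C_3(1-\delta_0)\le\frac15$. Let $\delta>\delta_0$, $J\ge i$ and
$R_0=X_J$.

The trace is invariant under cyclic permutations. By \eqref{eq:atom} and
\eqref{eq:sup}, Theorem~\ref{th:minor} applies with
\[
  \lambda_0=x_{i-2}x_{i-1}x_i,\qquad\lambda_1=x_{i+1}\cdots x_{J+1},\qquad
  \lambda_2=x_1,\qquad\lambda_3=x_2\cdots x_{i-3}.
\]
The set $\Maj(Y^{16})\setminus\Maj(R_0)$ is covered by $O(\log^2X)$ sets
$\mathfrak N$ satisfying \eqref{eq:range}. With Proposition~\ref{pr:inter}
we obtain
\begin{equation}\label{eq:allminor}
  \int_{\theta\notin\Maj(R_0)}\abs{S(\theta)}^2d\theta
  \ll X^{-1}\bigl(X^{-\eta}+R_0^{-1/5}\bigr).
\end{equation}

It remains to treat the major arcs. Let $k$ be the least integer with
$2^k\ge R_0$. Let $\Maj_0$ consist of the points $a/q+\xi$ with
$\gcd(a,q)=1$, $\abs\xi\le R_0/X$ and
\[
  q=q_1q_2,\qquad q_1\mid M^k,\qquad q_2\le R_0,\qquad\gcd(q_2,M)=1.
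\]
Then $\Maj_0\supset\Maj(R_0)$, and the denominators are $\ll R_0^C$. Here
and in the next formula the exponents $c,C$ depend on $\Lambda$ but not on
$J$ or $B'$.

We fix $h=x_2\cdots x_{J+1}$ and apply Lemma~\ref{le:count}, now for
$\Lambda$, to the variable $x_1$. Multiplication by $h$ permutes
$\Lambda/\Lambda_q$, and the total weight in the definition of $x_1$ is
$\asymp X_1^{2\delta}$ by Lemma~\ref{le:pos}. So on $\Maj_0$ we have
\[
  S\Bigl(\frac aq+\xi\Bigr)
  =\E_{\lambda\in\Lambda/\Lambda_q}\e\Bigl(\frac{a\tr\lambda}q\Bigr)
  \int_\R\e(\xi Xw)\mathcal W(w)\,dw+O(R_0^CX^{-c}).
\]
Here $\mathcal W$ is the density of the product of two independent random
variables. The first has a density proportional to
$\chi_1(r)r^{2\delta-1}$. The second is $X_1X^{-1}(1,z_2)h\binom1{z_1}$,
which lies between two positive constants independent of $B'$. Thus
$\mathcal W$ has bounded support and bounded derivatives, uniformly in $X$.
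If $B'$ is large in terms of $\Lambda$ and $J$, then $\mathcal W\gg1$ on
$[1,2]$.

We now take $J$ so large that the arcs of $\Maj_0$ are disjoint and that
the error term integrates to $O(X^{-1}R_0^{-1})$. By the rapid decay of the
Fourier transform of $\mathcal W$,
\[
  \int_{\Maj_0}S(\theta)\e(-t\theta)\,d\theta
  =\frac{\mathfrak S(t)}X\mathcal W\Bigl(\frac tX\Bigr)
  +O\Bigl(\frac1{XR_0}\Bigr),
\]
where, by strong approximation,
\[
  \mathfrak S(t)=M^k\Prob_{\lambda\in\Lambda/\Lambda_{M^k}}
  \bigl(\tr\lambda\equiv t\bmod M^k\bigr)\sum_{q\le R_0}A_q(t).
\]
We may assume that $J$ is also large enough for the exceptional set in
Lemma~\ref{le:good} to have size $O(XR_0^{-1/5})$. That lemma and
Lemma~\ref{le:bad} give $\abs{\mathfrak S(t)}\gg(\log X)^{-C}$ for all the
other admissible $t\in[X,2X]$.

On the other hand, Parseval's identity and \eqref{eq:allminor} show that,
for some $c>0$,
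\[
  \sum_{X\le t\le2X}\abs{Xm(t)-\mathfrak S(t)\mathcal W(t/X)}^2\ll X^{1-2c}.
\]
Since $m(t)\ge0$, we deduce that $m(t)\gg X^{-1}(\log X)^{-C}$ for all
admissible $t\in[X,2X]$ with $O(X^{1-c})$ exceptions. By \eqref{eq:atom},
each such $t$ is the trace of $\gg X^{2\delta-1}(\log X)^{-C}$ distinct
elements of $\Lambda$ of norm $O(X)$. This completes the proof of
Theorem~\ref{th:mult}, and with it the proof of Theorem~\ref{th:main}.

\end{document}
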